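# Looking back from the front: genealogies of populations that expand by nonlinear diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** A population whose fecundity increases with crowding spreads by nonlinear diffusion. Etheridge, Kurtz, Letter, Ralph and Tsui conjectured that, when its density follows the porous medium equation with logistic growth, a sample from the front has a Kingman genealogy. We prove this for their individual-based model. If there are $N$ individuals per unit length, the effective population size is $5N/3$.

More generally, we treat populations whose density follows $\partial_tu=\partial_{xx}((\kappa+u)u)+u(1-u)$, throughout the range $0\le\kappa<1$ in which the front is pushed. The genealogy converges to Kingman's coalescent if $\kappa\le1/2$, and to the $\mathrm{Beta}(2-1/\kappa,1/\kappa)$-coalescent if $\kappa>1/2$. In each case we identify the time scale with its constant, the locations of the ancestors, and the random motion of the front.

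## 1 Introduction

When a species spreads into empty territory, the new range is settled by descendants of the few individuals that lived near its edge. How far back must we look to find the common ancestors of a sample taken there? Where did those ancestors live? Do lineages merge in pairs, or in bursts?

For a Fisher–KPP front the predicted genealogy is the Bolthausen–Sznitman coalescent (Brunet et al., 2006). Etheridge, Kurtz, Letter, Ralph and Tsui (2023), henceforth EKLRT, introduced individual-based models in which density-dependent fecundity produces nonlinear diffusion. For the porous medium equation with logistic growth, they found that a single lineage in the deterministic wave has a stationary law behind the front. On this evidence they conjectured, in their introduction, that the stochastic model coalesces differently from Fisher–KPP, and that a suitable limit gives Kingman's coalescent.

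We prove this conjecture as the case $\kappa=0$ of a result for populations whose deterministic limit is
$$\partial_tu=\partial_{xx}\big((\kappa+u)u\big)+u(1-u),\qquad 0\le\kappa<1. \tag{1.1}$$
A law of large numbers is not enough, because lineages meet only after a time that diverges with the population density. Over that time we must control a front at which the diffusion may degenerate, without a comparison principle or a dual process.

Birzu, Hallatschek and Korolev (2018, 2021) divided pushed fronts into *fully pushed* ones, predicted to have Kingman genealogies, and *semi-pushed* ones, predicted to have Beta genealogies. Birzu et al. (2019) extended the classification, non-rigorously, to density-dependent dispersal. Their exactly solvable examples include diffusivities that are affine in the density, as in (1.1).

The closest rigorous result is that of Etheridge and Penington (2022), who obtain Kingman's coalescent for a bistable Moran model with linear diffusion. Etheridge, Forien, Hughes and Penington (2026) prove Brownian fluctuations of fully pushed fronts for semilinear equations with Wright–Fisher noise, and leave genealogies and the semi-pushed case open. Tourniaire (2021), Schertzer and Tourniaire (2023) and Foutel-Rodier et al. (2024) analyse both regimes for branching Brownian motions without interaction. Forien et al. (2025) compute effective population sizes when there are finitely many classes of individuals, and apply their formula to fronts formally.

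Our proof uses the fact that fecundity and net growth are affine functions of the same local density. We do not treat other rates, higher dimensions, or the range $\kappa\ge1$.

**Structure of the paper.** Section 2 states the results, Section 3 gives examples, and Section 4 explains the ideas. Section 5 proves moment bounds that are uniform in time, and Section 6 shows that the population stays close to a travelling wave. The main theorems are proved in Section 7. Two calculations are left to the Appendix.

## 2 Model and main results

The parameters $\theta$, $\epsilon$ and $\kappa_N$ depend on $N$, and limits are taken as $N\to\infty$. We write $\rho_\epsilon(x)=\rho(x/\epsilon)/\epsilon$ and $\langle\phi,\eta\rangle=\int\phi\,d\eta$.

**Definition 2.1 (Population model).** The measure $\eta_t$ on $\mathbb R$ has an atom of mass $1/N$ at the location of each individual. Put
$$m=\rho_\epsilon*\eta_t,\qquad \gamma=\kappa_N+m .$$
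An individual at $x$ gives birth at rate $\theta\gamma(x)$ to one offspring, displaced by a centred Gaussian of variance $2/\theta$. It dies at rate $\theta\gamma(x)-(1-m(x))$.

This is the model of EKLRT with certain establishment and $F=1-m$. It does not explode, since the net per capita growth rate is at most one.

**Assumptions 2.2.**

1. The kernel $\rho$ is a continuous, even, positive definite probability density with $\rho(x)\le Ce^{-|x|}$, for example a Gaussian.
2. We have $\theta\to\infty$, $\epsilon\to0$ and $\delta_N:=\theta/N+1/(N\epsilon)\to0$.
3. We have $\kappa_N\ge1/\theta$ and $\kappa_N\to\kappa\in[0,1)$. If $\kappa\ge1/2$, we also require $\delta_N\le N^{-\delta}$ for some $\delta\in(0,1)$.
4. The initial populations are finite and deterministic. They are supported in $(-\infty,C]$ and satisfy $\rho_\epsilon*\eta_0\le C$, and $\langle e^x,\eta_0\rangle$ has a limit in $(0,\infty)$.

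The condition $\delta_N\to0$ says only that the noise is small and that an interaction neighbourhood holds many individuals. The bound $\kappa_N\ge1/\theta$ makes the death rate nonnegative, as EKLRT require. The initial population need not resemble a wave.

### 2.1 The front

Set
$$\alpha=1/\kappa\in(1,\infty],\qquad\beta=\min(\alpha,2),\qquad N_*=N/\theta,\qquad c=1+\kappa,\qquad c_N=1+\kappa_N .$$
Equation (1.1) has a travelling wave $w$ of speed $c$, which solves $(\kappa w+w^2)'=-w(1-w)$. Where $w>0$ it is given by
$$e^x=C_\kappa\,w^{-\kappa}(1-w)^{2+\kappa},\qquad C_\kappa=1/\mathrm B(1-\kappa,3+\kappa), \tag{2.1}$$
with $\mathrm B$ the Beta function. The constant is chosen so that $\pi(x)=e^xw(x)$ is a probability density. We define the position of the random front to be
$$X_t=\lambda^{-1}\log\langle e^{\lambda x},\eta_t\rangle,\qquad \lambda=\sqrt{\theta\log(1+1/\theta)} .$$

Two further quantities enter the time scale. First, let $\Lambda_N(p)=\theta(1+1/\theta)^{p^2}-\theta-1$. Then
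$$\kappa_N\Lambda_N(p)-c_N(p-1)\longrightarrow(p-1)(\kappa p-1). \tag{2.2}$$
The left side is convex and vanishes at $p=1$. If $\kappa>0$, it has a second zero $\alpha_N$, and $\alpha_N\to\alpha$.

Second, for $\kappa>1/2$ let $\omega_*$ be the bounded increasing solution of
$$\kappa y^2\omega''-y\omega'+\omega=\kappa\omega^2,\qquad\omega(y)\sim y\ \text{ as }y\downarrow0 .$$
It is unique, being a Fisher–KPP wave in the variable $\log y$ with a prescribed shift. Put $\Omega=\int_0^\infty\omega_*(y)^2y^{-\alpha-1}dy$.

The time scale $T_N$ is defined by
$$\frac1{T_N}=\begin{cases}\dfrac{2(1+\kappa)}{1-2\kappa}\,C_\kappa^2\,\mathrm B(2-2\kappa,5+2\kappa)\,N_*^{-1},&\kappa<1/2,\\[2mm] C_\kappa^2\,N_*^{-1}\displaystyle\int_1^{N_*}s^{1-\alpha_N}ds,&\kappa=1/2,\\[2mm](\alpha-1)\Gamma(\alpha)\,C_\kappa^\alpha\,\Omega\,N_*^{1-\alpha_N},&\kappa>1/2.\end{cases} \tag{2.3}$$

**Theorem 2.3 (Motion of the front).** *Under Assumptions 2.2, for each $t>0$ the population survives until time $tT_N$ with probability tending to one, and $\eta_{tT_N}(X_{tT_N}+\cdot)\to w(x)dx$ vaguely in probability. The finite-dimensional distributions of*
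$$\big(X_{tT_N}-X_0-c_NtT_N/\lambda\big)_{t\ge0}$$
*converge to those of the Lévy process $\mathcal X$ with*
$$\mathbb E e^{q\mathcal X_t}=\exp\Big(-t\,a_\beta\frac{q\,\Gamma(\beta-q)}{\Gamma(1-q)}\Big)\quad(0<q<1),\qquad a_\beta=\frac1{(\beta-1)\Gamma(\beta+1)} .$$
*For $\kappa\le1/2$, this is a standard Brownian motion with drift $-1/2$.*

### 2.2 The genealogy

Let $\Pi$ be the coalescent in which, when there are $n$ blocks, any given $k$ of them merge at rate $\mathfrak r_{n,k}$. For $\beta=2$ we take Kingman's coalescent, $\mathfrak r_{n,k}=\mathbf 1_{k=2}$. For $\beta<2$ we take the $\mathrm{Beta}(2-\beta,\beta)$-coalescent,
$$\mathfrak r_{n,k}=\mathrm B(k-\beta,n-k+\beta)/\mathrm B(2-\beta,\beta).$$

Fix $t>0$, an integer $n$, and a bounded interval $I$ with $\int_Iw>0$. At time $tT_N$, sample $n$ individuals uniformly from those in $X_{tT_N}+I$. By Theorem 2.3 this is possible with probability tending to one. Let $\Pi^N_s$ be the partition of the sample according to its ancestors at time $(t-s)T_N$.

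**Theorem 2.4 (Genealogy at the front).** *Under Assumptions 2.2:*

1. *The finite-dimensional distributions of $(\Pi^N_s)_{0\le s<t}$ converge to those of $\Pi$. If $\kappa\le1/2$, convergence also holds in the Skorohod topology.*
2. *At any times $0<s_1<\dots<s_k<t$, the positions of the ancestors relative to the front converge jointly with the partitions. Given $\Pi$, the limits, one for each block of each $\Pi_{s_j}$, are independent with density $\pi$.*

## 3 Examples

**The porous medium equation.** Take $\kappa_N=1/\theta$, so that individuals give birth at rate $1+\theta m$ and die at rate $(1+\theta)m$. Then (1.1) is $\partial_tu=\partial_{xx}(u^2)+u(1-u)$. We have $C_0=3$ and $w(x)=(1-e^{x/2}/\sqrt3)_+$, and Theorem 2.4 gives the conjecture of EKLRT.

**Corollary 3.1.** *If Assumptions 2.2 hold with $\kappa=0$, then the genealogy of a sample from the front, with time measured in units of $5N/(3\theta)$, converges to Kingman's coalescent.*

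One unit of model time is $\theta$ generations in the bulk, so the effective population size is $5N/3$. Up to translation, $\pi$ is the stationary density found in Section 3.2 of EKLRT. It therefore still describes lineages on the time scale of coalescence.

**A transition caused by dispersal alone.** Now take $\kappa_N=\kappa>0$, and suppose for simplicity that $\log N=o(\theta)$. Since $\alpha_N=\alpha+O(1/\theta)$, we obtain the following regimes, all with the same logistic growth term.

| Range | Order of $T_N$ | Genealogy |
|---|---|---|
| $\kappa<1/2$ | $N_*$ | Kingman |
| $\kappa=1/2$ | $N_*/\log N_*$ | Kingman |
| $1/2<\kappa<1$ | $N_*^{1/\kappa-1}$ | $\mathrm{Beta}(2-1/\kappa,1/\kappa)$ |

## 4 Heuristics

Two lineages with independent locations of law $\pi$ should coalesce at rate $2N_*^{-1}\int(\kappa+w)\pi^2/w$. For $\kappa=0$ this equals $3/(5N_*)$. For $\kappa>0$ we have $w(x)\asymp e^{-x/\kappa}$ at $+\infty$, so the integral diverges exactly when $\kappa\ge1/2$.

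The proof runs forwards in time and follows heritable neutral colours, as in Hallatschek and Nelson (2008). It has three ingredients.

First, $e^{-ct}\int e^xu\,dx$ is conserved by (1.1). For $\kappa=0$, this kind of weighted conservation law goes back to Kamin and Rosenau (2004). It has an exact counterpart for each colour of the particle system, whatever the other individuals are doing. This spares us from linearising around the wave.

Second, a weighted $H^{-1}$ norm built from the dispersal kernel controls the local density for all time. The same norm gives a two-block estimate in the sense of Guo, Papanicolaou and Varadhan (1988), and this identifies the nonlinear term by a compensated compactness argument (Tartar, 1979). An entropy, in the spirit of Fife and McLeod (1977), then shows that at late times the population is a wave in which the colours are well mixed.

Third, far ahead of the front the population is a branching random walk. We use the multiplicative martingale of that walk (McKean, 1975; Neveu, 1988) as a test function; Berestycki et al. (2013) use a related martingale limit to measure large families. Applied to this function, our generator leaves only a term proportional to the local density. The effect of rare excursions into the tip is thus expressed as an average over the front, where the density is known.

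## 5 Moment bounds

### 5.1 Preliminaries

From now on we replace the position $x$ at time $t$ by $\lambda x-c_Nt$, and $(N,\epsilon)$ by $(N/\lambda,\lambda\epsilon)$. This leaves $m$ unchanged and preserves the assumptions, after decreasing $\delta$ if necessary. Formula (2.3) remains true up to a factor $1+o(1)$, which is all that we use.

Individuals now drift at velocity $-c_N$, and dispersal has variance $\sigma^2=2\log(1+1/\theta)$. Let $Q$ be convolution with the dispersal law and put $L=\theta(Q-1)$. Then $(L-1)e^{px}=\Lambda_N(p)e^{px}$, and $\Lambda_N(1)=0$.

Give each individual one of $d$ heritable colours, so that $\eta=\sum_i\eta^i$. The generator $\mathcal G$ satisfies
$$\mathcal G\langle\phi,\eta^i\rangle=\big\langle\gamma\,(L-1)\phi+c_N(\phi-\phi'),\eta^i\big\rangle. \tag{5.1}$$
Hence $Z^i=\langle e^x,\eta^i\rangle$ is a nonnegative local martingale. Write $\mathbf Z=(Z^i)_i$ and $Z=\sum_iZ^i$, so that $\log Z_t=\lambda X_t-c_Nt+\log\lambda$. With $\tau_K=\inf\{t:Z_t>K\}$,
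$$\mathbb P(\tau_K<\infty)\le Z_0/K. \tag{5.2}$$

For $0<p\le3$ define
$$Y_p=\langle e^{px},\eta\rangle,\qquad M_p=\langle e^{px}m,\eta\rangle,\qquad D_p=\langle e^{px}m^2,\eta\rangle ,$$
and note that $M_p^2\le Y_pD_p$. For a kernel $\psi$ put
$$H_p[\psi]=\iint e^{p(x+y)/2}\psi(x-y)\,\eta(dx)\eta(dy),\qquad\|\psi\|_{(p)}=\int e^{p|z|/2}\sup_{|z'-z|\le2\epsilon}|\psi(z')|\,dz .$$
Let $\widehat H_p[\psi]$ be the same double integral with an additional factor $\gamma(x)$. For even $\psi$, adding up the effects of births, deaths and drift gives
$$\begin{aligned}\mathcal GH_p[\psi]={}&2\iint\gamma(x)\,(L_x-1)\big[e^{p(x+y)/2}\psi(x-y)\big]\eta(dx)\eta(dy)\\&+c_N(2-p)H_p[\psi]+O\big(\theta|\psi(0)|/N\big)(Y_p+M_p).\end{aligned} \tag{5.3}$$
Throughout, $N$ is large, and constants do not depend on $N$ or on time.

**Lemma 5.1.** *We have $|H_p[\psi]|\le C\|\psi\|_{(p)}M_p$ and $|\widehat H_p[\psi]|\le C\|\psi\|_{(p)}(M_p+D_p)$. If $p<1$, then $Y_p\le Z+C_pM_p^{1/2}$.*

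**Proof.** Let $n_j,n_j',n_j''$ be the $\eta$-integrals of $1,m,m^2$ over $I_j=[j\epsilon,(j+1)\epsilon)$. The kernel $\rho$ is bounded below near zero. Cutting $I_j$ into a fixed number of short pieces therefore gives $n_j^2\le C\epsilon n_j'$. Since $(n_j')^2\le n_jn_j''$, it follows that
$$n_j\le C\epsilon^{2/3}(n_j'')^{1/3},\qquad n_j'\le C\epsilon^{1/3}(n_j'')^{2/3}. \tag{5.4}$$
Thus $n_jn_k\le C\epsilon(n_j'+n_k')$ and $n_j'n_k\le C\epsilon(n_j''+n_k'')$. On $I_j\times I_k$,
$$e^{p(x+y)/2}\le Ce^{p|j-k|\epsilon/2}\min(e^{pj\epsilon},e^{pk\epsilon}).$$
Summing over $j$ and $k$ proves the first two bounds. For the third, the half-line $x\ge0$ contributes at most $Z$, and we apply Cauchy–Schwarz to $\sum_{j<0}e^{pj\epsilon}(\epsilon n_j')^{1/2}$. ∎

Applying the lemma to $\psi(z)=\rho_\epsilon(z)(e^{pz/2}-1)$ gives
$$\widehat H_p[\rho_\epsilon]=D_p+\kappa_NM_p+O(\epsilon)(M_p+D_p). \tag{5.5}$$

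We next construct the kernel of our $H^{-1}$ norm. Let $\mathfrak n_t$ be the centred Gaussian density of variance $t$. Put $A=400$ and $r=\theta/(\theta+A)$. For $\epsilon\le\ell\le1/10$, set
$$G=\frac1\theta\sum_{n\ge1}r^n\mathfrak n_{n\sigma^2},\qquad g_\ell=r\big(\rho_\ell/\theta+G*\rho_\ell\big),$$
$$b_p=(A-1)rG+\theta\big[e^{p^2\sigma^2/8}G(\cdot+p\sigma^2/2)-G\big].$$
The following is proved in the Appendix.

**Lemma 5.2.** *We have $G(z)+|b_p(z)|\le Ce^{-5|z|}$. Outside any fixed neighbourhood of zero, $G$ and $b_p$ are Lipschitz, uniformly in large $N$.*

By construction, $Qg_\ell=G*\rho_\ell$ and $Lg_\ell=Ag_\ell-\rho_\ell$. Completing the square shows that
$$Q(e^{p\,\cdot/2}g_\ell)(z)=e^{pz/2+p^2\sigma^2/8}\,(Qg_\ell)(z+p\sigma^2/2).$$
Since $\theta g_\ell(0)/N\le C\delta_N$, equation (5.3) becomes
$$\mathcal GH_p[g_\ell]=-2\frac{\theta+1}{\theta+A}\widehat H_p[\rho_\ell]+2\widehat H_p[b_p*\rho_\ell]+c_N(2-p)H_p[g_\ell]+O(\delta_N)(Y_p+M_p). \tag{5.6}$$

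### 5.2 A Lyapunov function

We fix three exponents.

- If $\kappa<1/2$, choose $2<p_+=p_*<\min(3,\alpha)$.
- If $\kappa\ge1/2$, choose $1<p_+<\alpha<p_*<3$ with $p_*-p_+<\delta$.
- In both cases put $p_-=\min(1/4,p_*-1)$.

Then $p_-\le p_*-1<p_+$ and $p_*>\beta$. With $\psi_0(z)=1/\cosh(z/4)$ and constants $B_0,B_1$ chosen below, define
$$V=Y_{p_-}+Y_{p_+}+B_1\big(H_{p_-}[g_\epsilon+B_0\psi_0]+H_{p_*}[g_\epsilon]\big),$$
$$U=Y_{p_-}+Y_{p_+}+M_{p_-}+M_{p_*}+D_{p_-}+D_{p_*}.$$
By Lemma 5.1, $Z\le V\le CU$.

Call a sequence of deterministic coloured initial states *admissible* if $\sup_NV_0<\infty$. The initial states in Assumptions 2.2 are admissible.

**Proposition 5.3.** *For admissible initial states and each $K$, there is a constant $C_K$ such that, for all large $N$ and all $t\ge0$,*
$$\mathbb E[V_t;\,t<\tau_K]+\mathbb E\int_t^{t+1}U_s\mathbf 1_{s<\tau_K}\,ds\le C_K .$$

**Proof.** We work on $\{Z\le K\}$. Say that a quantity is of *lower order* (l.o.) if, for every $\iota>0$, it is at most $\iota U+C_{\iota,K}$ for all large $N$.

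Lemma 5.1 and $M_p^2\le Y_pD_p$ give $Y_{p_-}+M_{p_-}\le C_K(1+D_{p_-}^{2/3})$, so these two terms are of lower order. By interpolation between exponents, so are $Y_{p_*-1}$ and $M_{p_*-1}$.

The term $\delta_NY_{p_*}$ is also of lower order. This is immediate if $\kappa<1/2$. Otherwise, every individual has $e^x\le KN$, and so $\delta_NY_{p_*}\le N^{-\delta}(KN)^{p_*-p_+}Y_{p_+}$.

For $p\in\{p_-,p_*\}$, equations (5.5) and (5.6) and Lemma 5.2 now yield
$$\mathcal GH_p[g_\epsilon]\le-D_p-\kappa_NM_p+C\widehat H_p[e^{-5|\cdot|}]+CH_p[e^{-5|\cdot|}]+\text{l.o.} \tag{5.7}$$
For $p=p_*$, we use $e^{p(x+y)/2-5|x-y|}\le e^{(p-1)x}e^y$. The two double integrals are then at most $CK(Y_{p_*-1}+M_{p_*-1})$, which is of lower order.

For $p=p_-$, the function $k=e^{p(x+y)/2}\psi_0(x-y)$ satisfies $\partial_x^2k\le(3/8)^2k$ and $|\partial_x^4k|\le Ck$. Hence $(L_x-1)k\le-k/2$, and (5.3) gives
$$\mathcal GH_{p_-}[\psi_0]\le-\widehat H_{p_-}[\psi_0]+\text{l.o.}$$
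As $\psi_0\ge e^{-5|\cdot|}$, a large enough $B_0$ cancels the first double integral in (5.7). The second is at most $CM_{p_-}$.

Finally, (5.1), (2.2), the inequalities $1<p_+<\alpha$ and $M_{p_+}^2\le Y_{p_+}D_{p_+}$ give constants $c_1,C_1>0$ with
$$\mathcal G(Y_{p_-}+Y_{p_+})\le-c_1Y_{p_+}+C_1(D_{p_-}+D_{p_*})+\text{l.o.}$$
Take $B_1=C_1+1$. For both ranges of $\kappa$ we have $M_{p_*}\le C(Y_{p_+}+D_{p_*}+\kappa_NM_{p_*})$. Adding our inequalities therefore gives
$$\mathcal GV\le C_K-c_2U\le C_K-c_3V\qquad\text{on }\{Z\le K\}.$$
Both bounds follow from Dynkin's formula, applied up to $\tau_K$ to $e^{c_3t}V_t$ and then to $V_t$, with localisation and Fatou's lemma. ∎

## 6 Convergence to the travelling wave

For $\mathbf z\in[0,\infty)^d$ write $|\mathbf z|=\sum_iz_i$, and put
$$w_{\mathbf z}=w(\cdot-\log|\mathbf z|),\qquad w^i_{\mathbf z}=(z_i/|\mathbf z|)\,w_{\mathbf z}.$$
Both are taken to be zero when $\mathbf z=0$.

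**Proposition 6.1.** *Take admissible initial states, times $t_N\to\infty$, and $\phi\in C_c(\mathbb R)$. With $\mathbf z_N=\mathbf Z_{t_N}$, the following tend to zero in probability:*
$$\langle\phi,\eta^i_{t_N}\rangle-\int\phi\,w^i_{\mathbf z_N},\qquad\int_{t_N-1}^{t_N}\langle\phi m,\eta^i_t\rangle dt-\int\phi\,w_{\mathbf z_N}w^i_{\mathbf z_N},\qquad\int_{t_N-1}^{t_N}\|\mathbf Z_t-\mathbf z_N\|dt .$$

Looking back from time $t_N$, we shall see a solution of the limiting equation that has existed for an infinite time. The next lemma classifies such solutions. We prove it in Section 6.2.

**Lemma 6.2.** *Let $u^i\ge0$ and $u=\sum_iu^i$ satisfy*
$$\partial_tu^i=(\partial_{xx}-1)\big((\kappa+u)u^i\big)+c(u^i+\partial_xu^i) \tag{6.1}$$
*in distributions on $(-\infty,0)\times\mathbb R$. Put $\mathcal W(t)=\int(e^{p_-x}+e^{p_+x})(u+u^3)dx$, and suppose that $\liminf_{T\to\infty}T^{-1}\int_{-T}^0\mathcal W<\infty$. Then there is a constant $\mathbf z$ such that $u^i=w^i_{\mathbf z}$ almost everywhere.*

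### 6.1 Identification of the limit

**Proof of Proposition 6.1.** By (5.2), it suffices to work on $E_N=\{\tau_K>t_N\}$ with $K$ fixed. Shift time so that $t_N$ becomes $0$, and replace the population by zero off $E_N$. All martingales below are those of the original process stopped at $\tau_K$.

*Step 1: tightness.* For $\phi\in C_c^\infty$ we have $|L\phi-\phi''|\le o(1)e^{-|x|}$. The drift (5.1) is therefore bounded by $C(Z+M_1)\le C_K(1+U^{1/2})$. The angle bracket of the martingale part grows at rate at most $C(\theta/N)(Z+M_1)$.

By Proposition 5.3, the martingales vanish on bounded time intervals, and the $\eta^i$ are tight with vaguely continuous limits. The measures $m\,\eta^i_t(dx)dt$ and $m^2\eta_t(dx)dt$ on $(-\infty,0]\times\mathbb R$ are also vaguely tight. Pass to a subsequence along which all of these converge, almost surely in a Skorohod representation. Call the limits $u^i$, $P^i$ and $S$, and put $u=\sum u^i$ and $P=\sum P^i$.

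By (5.4), the averages of $\eta$ and of $m\eta$ over the intervals $I_j$ are bounded in weighted $L^3$ and $L^{3/2}$ respectively. By lower semicontinuity, $u^i$ and $P^i$ are functions, and
$$\sup_{t\le0}\mathbb E\int_{t-1}^t\!\int(e^{p_-x}+e^{p_+x})(u+u^3+P^{3/2})<\infty. \tag{6.2}$$
Passing to the limit in (5.1) gives (6.1), but with $P^i$ in place of $uu^i$. The next two steps show that these agree.

*Step 2: an upper bound.* Fix a nonnegative $\chi\in C_c^\infty(-\infty,0)$. We claim that, almost surely,
$$\iint\chi(t)e^x(S+\kappa P)\le\iint\chi(t)e^x(P+\kappa u)u. \tag{6.3}$$

We first check that the martingale part of $H_1[g_\ell]$ vanishes, uniformly in $\ell\in[\epsilon,1/10]$. Put $k(x)=\int e^{(x+y)/2}g_\ell(x-y)\eta(dy)$. Then $k\le CZ(1+1/(\theta\epsilon))$, so $(\theta/N)\|k\|_\infty\le C_K\delta_N$.

A birth or death at $x$ changes $H_1[g_\ell]$ by at most $2k(x)/N+e^xg_\ell(0)/N^2$. Since $e^x\le KN$ on the support of $\eta$, the angle bracket grows at rate at most
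$$C_K\delta_N\langle\gamma(k+Qk),\eta\rangle+C_K\delta_N^2\langle\gamma e^x,\eta\rangle\le C_K\delta_NU,$$
by Lemmas 5.1 and 5.2. The martingale part therefore vanishes.

Lemma 5.2 also shows that
$$\lim_{\ell\to0}\limsup_N\big(\|g_\epsilon-g_\ell\|_{(1)}+\|b_1*(\rho_\epsilon-\rho_\ell)\|_{(1)}\big)=0 .$$
Integrate $\chi$ against $dH_1[g_\epsilon-g_\ell]$ and integrate by parts in time. Equation (5.6), Lemma 5.1 and Proposition 5.3 give
$$\lim_{\ell\to0}\limsup_N\mathbb E\Big|\int\chi\,\big(\widehat H_1[\rho_\epsilon]-\widehat H_1[\rho_\ell]\big)dt\Big|=0. \tag{6.4}$$

By (5.5), we may replace $\widehat H_1[\rho_\epsilon]$ in (6.4) by $D_1+\kappa_NM_1$. The lower limit of its integral is at least the left side of (6.3).

For fixed $\ell$, we have in probability
$$\int\chi\,\widehat H_1[\rho_\ell]\,dt\to\int\chi\iint e^{(x+y)/2}\rho_\ell(x-y)(P+\kappa u)(t,x)\,u(t,y)\,dx\,dy\,dt .$$
Indeed, with a compact cutoff in $(x,y)$, the integral against $\eta_t(dy)$ converges uniformly in $(t,x)$. The region $|x|+|y|>R$ contributes at most $Ce^{-c_0R}U$, by Lemma 5.1 with exponents $p_-$, $1$ and $p_+$.

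As $\ell\to0$, the limit tends to the right side of (6.3), by (6.2) and Hölder's inequality. This proves the claim.

*Step 3: lower bounds.* Let $\zeta\ge0$ and $\phi$ be continuous, compactly supported functions of $(t,x)$. Apply positive definiteness of $\rho_\epsilon$ to the measure $\zeta\eta-\phi\,dx$, and use $2\zeta(x)\zeta(y)\le\zeta(x)^2+\zeta(y)^2$. In the limit we obtain
$$\iint\zeta^2P\ge\iint(2\zeta\phi u-\phi^2).$$
Letting $\phi\to\zeta u$ in $L^2$ shows that $P\ge u^2$. Next,
$$0\le\lim_N\int\langle\zeta(m-\phi)^2,\eta_t\rangle dt=\iint\zeta\,(S-2\phi P+\phi^2u). \tag{6.5}$$
Letting $\phi\to u$ in $L^3_{\rm loc}$ gives $S-uP\ge u(P-u^2)\ge0$.

Comparison with (6.3) forces $S=uP=u^3$. The right side of (6.5) therefore tends to zero as $\phi\to u$. Since $\eta^i\le\eta$, Cauchy–Schwarz gives $P^i=uu^i$.

*Step 4: conclusion.* By (6.2) and Fatou's lemma, Lemma 6.2 applies almost surely. By vague continuity, the limit of $\eta^i_t$ is $w^i_{\mathbf z}$ for every $t\le0$, where $\mathbf z$ is random but does not depend on $t$. The bounds on $Y_{p_\pm}$ imply that $\mathbf Z_t\to\mathbf z$ in probability for every $t\le0$. The three assertions follow. ∎

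### 6.2 Solutions defined for all negative times

**Proof of Lemma 6.2.** Testing (6.1) against cutoffs of $e^x$ shows that $z_i=\int e^xu^i\,dx$ is constant in time. We may assume that $\mathbf z\ne0$.

Put $\Phi(u)=\kappa u+u^2$ and $f(u)=u(1-u)$. Then $\Phi+f=cu$ and
$$\partial_tu=\partial_{xx}\Phi(u)+c\,\partial_xu+f(u).$$
In this proof only, set
$$a=\frac\kappa{2+\kappa},\qquad p=\frac{1+\kappa}{2+\kappa},\qquad h(u)=\frac{u^{2-a}}{2-a}-\frac{u^{1-a}}{1-a}.$$
These are chosen so that
$$h''=\frac{u^{-1-a}}{2+\kappa}\,\Phi',\qquad(p-1)h'=\frac{u^{-1-a}}{2+\kappa}\,f. \tag{6.6}$$
Our entropy and its dissipation are
$$\mathcal H(u)=\int e^{px}h(u)\,dx,\qquad\mathcal D(u)=\frac1{2+\kappa}\int_{u>0}e^{px}u^{-1-a}\big(\partial_x\Phi(u)+f(u)\big)^2dx.$$
Note that $e^{px}u^{1-a}=(e^{cx/2}u)^{1-a}$ and $p_-<c/2<p_+$. Hölder's inequality gives, for $R\ge0$,
$$\int_{|x|\ge R}e^{px}(u^{1-a}+u^3)\,dx\le Ce^{-c_0R}(1+\mathcal W). \tag{6.7}$$

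*Step 1: $\frac d{dt}\mathcal H\le-\mathcal D$ in distributions.* Let a bar denote the average over $[x,x+\ell]$, and let $\nabla_\ell$ be the corresponding difference quotient. Take $j\in C^2$ with $j(0)=j'(0)=0$ and $0\le j''\le C$. The averaged equation gives
$$\frac d{dt}\int e^{px}j(\bar u)=-\int e^{px}\Big[j''(\bar u)\nabla_\ell u\,\nabla_\ell\Phi(u)+pj'(\bar u)\nabla_\ell\Phi(u)+cp\,j(\bar u)-j'(\bar u)\overline{f(u)}\Big]. \tag{6.8}$$
For fixed $\ell$ this is justified by mollification, because $u\in L^1\cap L^3(e^{px}dx\,dt)$ locally in time.

First take $j=u^2/2$. Since $\nabla_\ell\Phi(u)=(\kappa+u+u(\cdot+\ell))\nabla_\ell u$, Young's inequality absorbs the second term into the first. Locally in time, we obtain a bound on
$$\iint e^{px}\big(\kappa+u+u(\cdot+\ell)\big)|\nabla_\ell u|^2$$
that is uniform in $\ell$. Thus $\kappa u$ and $u^2$ have spatial derivatives in weighted $L^2$ and $L^{3/2}$ respectively. For almost every $t$, therefore, $u$ is continuous, and it is locally absolutely continuous where it is positive.

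Now let $\ell\to0$ in (6.8), using Fatou's lemma on the first term. With $\Psi_j(u)=\int_0^uj'\Phi'$, we get
$$\frac d{dt}\int e^{px}j(u)\le-\int e^{px}\big[j''\Phi'\,(\partial_xu)^2\mathbf 1_{u>0}-p^2\Psi_j+cp\,j-j'f\big]. \tag{6.9}$$
For $j(u)=u$ this holds with equality, by the equation itself. So (6.9) holds for $j=h(\iota+\cdot)-h(\iota)$ with $\iota>0$.

Let $\iota\downarrow0$. Fatou's lemma applies to the gradient term, and all other terms are dominated by $C(u^{1-a}+u^3)$. Hence (6.9) holds for $j=h$.

By (6.6), the integrand of $\mathcal D$ is $e^{px}$ times
$$(\Phi'\partial_xu+f)\big(h''\partial_xu+(p-1)h'\big)=h''\Phi'(\partial_xu)^2+(p-1)fh'+\partial_x\big(fh'-ch+p\Psi_h\big).$$
The last term is integrable by Cauchy–Schwarz. We integrate it by parts on each component of $\{u>0\}$, noting that its primitive vanishes at $u=0$. This shows that the right side of (6.9), for $j=h$, is $-\mathcal D$.

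*Step 2: the wave minimises $\mathcal H$.* By (6.6), $e^{(p-1)x}h'(w_{\mathbf z})$ equals a constant $-k_0$ on $\{w_{\mathbf z}>0\}$. If $\kappa=0$, it equals $-e^{-x/2}\ge-k_0$ on $\{w_{\mathbf z}=0\}$. Consequently
$$\int e^{px}h'(w_{\mathbf z})(u-w_{\mathbf z})\ge-k_0\int e^x(u-w_{\mathbf z})=0 .$$
By strict convexity, $\mathcal H(u)\ge\mathcal H(w_{\mathbf z})$, with equality only if $u=w_{\mathbf z}$.

*Step 3: the total density.* For some $C$, the set of times at which $\mathcal W\le C$ has infinite measure, and $\mathcal H$ is bounded on that set. Steps 1 and 2 then give $\int_{-\infty}^0\mathcal D\,dt<\infty$. We can therefore choose $t_n\to-\infty$, avoiding any given null set, with $\mathcal W(t_n)\le C$ and $\mathcal D(u(t_n))\to0$.

Along this sequence $\partial_x\Phi(u)+f(u)\to0$ in $L^1_{\rm loc}$, by Cauchy–Schwarz. Thus $\Phi(u(t_n))$ is bounded in $W^{1,1}_{\rm loc}$. A subsequence of $u(t_n)$ converges almost everywhere, and boundedly on compact sets, to a solution $v$ of $\Phi(v)'=-f(v)$. The tail bounds give $\int e^xv=|\mathbf z|$ and $\mathcal H(u(t_n))\to\mathcal H(v)$.

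If $v\ge1$ at some point, then $v\ge1$ to the right of that point, contradicting $\int e^xv<\infty$. So $v$ is a translate of $w$, and in fact $v=w_{\mathbf z}$. The nonincreasing function $\mathcal H(u(t))$ thus approaches its minimum along $t_n\to-\infty$. It must be constant, and so $u=w_{\mathbf z}$.

*Step 4: the colours.* On the open interval $\{w_{\mathbf z}>0\}$, put
$$\varpi=e^xw_{\mathbf z},\qquad\gamma=\kappa+w_{\mathbf z},\qquad\zeta=u^i/w_{\mathbf z}-z_i/|\mathbf z| .$$
Equation (6.1) becomes $\varpi\,\partial_t\zeta=\partial_x(\gamma\varpi\,\partial_x\zeta)$, so $\zeta$ is smooth by interior parabolic regularity. Also $|\zeta|\le1$ and $\int\varpi\zeta=0$.

There are compactly supported cutoffs $\chi_n\uparrow1$ with $\int\gamma\varpi(\chi_n')^2\to0$. This is because $\varpi$ is integrable and, when $\kappa=0$, $\gamma\varpi$ vanishes quadratically at the edge. Testing with $\chi_n^2\zeta$ gives, for $s<t$,
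$$\int\varpi\zeta(t)^2+\int_s^t\!\int\gamma\varpi(\partial_x\zeta)^2\le\int\varpi\zeta(s)^2\le|\mathbf z| .$$
Along some sequence $s\to-\infty$, therefore, $\zeta(s)$ converges locally uniformly to a constant. The constant is zero because $\int\varpi\zeta=0$. The same inequality now gives $\zeta\equiv0$. ∎

## 7 Proofs of the results for the front and the genealogy

### 7.1 A test function

Setting $m=0$ in our dynamics gives a branching random walk with birth rate $\theta\kappa_N$, death rate $\theta\kappa_N-1$ and drift $-c_N$. Start it from one particle at zero, and let $W$ be the limit of the martingale $W_t=\sum_je^{x_j(t)}$.

By Biggins (1992, Theorem 1), such a martingale converges in $L^p$, for $p\in(1,2]$, if $\mathbb EW_1^p<\infty$ and $\mathbb E\sum_je^{px_j(1)}<1$. The first condition holds because the birth rate is constant and the displacements are Gaussian. By (2.2), the second holds for $p=p':=\min(p_+,2)$. Hence $\mathbb EW=1$.

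Put
$$\varphi(y)=\mathbb Ee^{-yW},\qquad\omega(y)=\theta\big(1-\varphi(y/\theta)\big).$$
The walk survives with probability $1/(\theta\kappa_N)$, so $\omega(y)\le\min(y,1/\kappa_N)$.

The branching property gives $\varphi(y)=\mathbb E\prod_j\varphi(ye^{x_j(t)})$. Differentiating at $t=0$, with $Q$ and $L$ acting in the variable $\log y$, we find that
$$\Theta:=(1-L)\omega+\omega\,Q\omega=\frac{c_N}{\kappa_N}(\omega-y\omega')\ge0. \tag{7.1}$$
Let $I_\beta=\int e^{\beta x}w^2dx$. The next lemma is proved in the Appendix.

**Lemma 7.1.** *We have $0\le y-\omega(y)\le Cy^{p'}$. The functions $R_N(y)=T_NN_*\Theta(y/N_*)$ converge to $(a_\beta/I_\beta)y^\beta$, locally uniformly on $(0,\infty)$. Moreover, $R_N(y)\le C(y+y^{p''})$ for some $p''\in(1,p_*)$.*

For $\mathbf s\in(0,\infty)^d$ define
$$\mathcal E=\prod_j\varphi\big(s_{i(j)}e^{x_j}/N\big),$$
where the product is over the individuals of our population, with positions $x_j$ and colours $i(j)$. Let $\mathcal E_j$ be the product with the $j$th factor omitted.

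The part of $\mathcal G$ that does not involve $m$ annihilates $\mathcal E$. What remains consists of births at rate $\theta m$ and deaths at rate $(\theta+1)m$. This gives the exact identity
$$T_N\,\mathcal G\mathcal E=\frac1N\sum_j\mathcal E_j\,m(x_j)\,R_N\big(s_{i(j)}e^{x_j}\big). \tag{7.2}$$
Also $0\le\varphi(y)-e^{-y}\le\varphi(y)-1+y\le C\theta^{p'-1}y^{p'}$, and therefore
$$|\mathcal E-e^{-\mathbf s\cdot\mathbf Z}|\le CN_*^{1-p'}Y_{p'},\qquad0\le\mathcal E_j-\mathcal E\le Ce^{x_j}/N. \tag{7.3}$$

### 7.2 The frequencies of the colours

Fix a colouring of $\{1,\dots,n\}$ that uses colour $i$ exactly $n_i$ times, and write $\mathbf n=(n_i)_i$. Let $\mathfrak m_{\mathbf n}(t,\mathbf p)$ be the probability of obtaining this colouring when the blocks of $\Pi_t$ are coloured independently with law $\mathbf p$. Conditioning on the first merger gives
$$\partial_t\mathfrak m_{\mathbf n}=\sum_i\sum_{k=2}^{n_i}\binom{n_i}k\mathfrak r_{n,k}\,\mathfrak m_{\mathbf n-(k-1)\mathbf e_i}-\sum_{k=2}^n\binom nk\mathfrak r_{n,k}\,\mathfrak m_{\mathbf n}. \tag{7.4}$$
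The system is triangular, so it has a unique solution with $\mathfrak m_{\mathbf n}(0,\mathbf p)=\mathbf p^{\mathbf n}:=\prod_ip_i^{n_i}$.

**Proposition 7.2.** *Take admissible initial states with $\mathbf Z_0\to\mathbf z_0\ne0$, and fix $t>0$. Then $\log(Z_{tT_N}/Z_0)$ converges in law to $\mathcal X_t$, and*
$$\mathbb E\big[(\mathbf Z_{tT_N}/Z_{tT_N})^{\mathbf n};\,Z_{tT_N}>0\big]\to\mathfrak m_{\mathbf n}(t,\mathbf z_0/|\mathbf z_0|).$$

**Proof.** *Step 1: averaging.* Define the bounded continuous function
$$\mathcal A_{\mathbf s}(\mathbf z)=a_\beta|\mathbf z|^{\beta-1}e^{-\mathbf s\cdot\mathbf z}\sum_is_i^\beta z_i .$$
Fix $K$, and for integers $k\ge1$ put
$$e_{N,k}=\mathbb E\Big[\Big|\int_{k-1}^k\big(T_N\mathcal G\mathcal E-\mathcal A_{\mathbf s}(\mathbf Z)\big)dt\Big|;\ \tau_K>k\Big].$$
By (7.2) and Lemma 7.1, $T_N\mathcal G\mathcal E\le CU$, so the $e_{N,k}$ are uniformly bounded. We claim that $e_{N,k}\to0$ whenever $N,k\to\infty$.

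Insert into (7.2) a continuous cutoff equal to one on $[-R,R]$. The error is at most $Ce^{-c_0R}(M_{p_-}+M_{p_*})$. The remaining sum is at most $C_RM_1\le C_R(KU)^{1/2}$, so its integral is uniformly integrable.

In that sum, (7.3) and Lemma 7.1 let us replace $\mathcal E_j$ by $e^{-\mathbf s\cdot\mathbf Z}$, and $R_N$ by its limit. We then apply Proposition 6.1 and let $R\to\infty$, using
$$\int e^{\beta x}w_{\mathbf z}w^i_{\mathbf z}\,dx=I_\beta\,z_i|\mathbf z|^{\beta-1}.$$
The tails of this integral are uniformly small for $|\mathbf z|\le K$. This proves the claim.

Sum over $k\le tT_N$, divide by $T_N$, and use (5.2). We find that
$$\int_0^{tT_N}\mathcal G\mathcal E\,dv-\int_0^t\mathcal A_{\mathbf s}(\mathbf Z_{vT_N})\,dv\to0\quad\text{in probability.}$$
The first integral is the compensator of a submartingale with values in $[0,1]$, so its second moment is at most $2$. We may therefore take expectations. With (7.3), this gives
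$$\mathbb Ee^{-\mathbf s\cdot\mathbf Z_{tT_N}}=e^{-\mathbf s\cdot\mathbf z_0}+\int_0^t\mathbb E\mathcal A_{\mathbf s}(\mathbf Z_{vT_N})\,dv+o(1).$$

The integrals are uniformly Lipschitz in $t$, and $\mathbb EZ_{tT_N}\le Z_0$. By a diagonal argument over rational $\mathbf s$, every subsequence has a further subsequence along which $\mathbf Z_{tT_N}$ converges in law for all $t$. The limit laws $\nu_t$ have bounded first moments and satisfy
$$\int e^{-\mathbf s\cdot\mathbf z}\,d\nu_t=e^{-\mathbf s\cdot\mathbf z_0}+\int_0^t\!\int\mathcal A_{\mathbf s}\,d\nu_v\,dv. \tag{7.5}$$

*Step 2: moments.* Equation (7.5) describes time-changed stable branching processes, whose connection with Beta-coalescents is due to Birkner et al. (2005). We extract what we need directly.

For $q\in(0,1)$ and $n=\sum n_i\ge1$, put
$$F_{\mathbf n}(t)=\int_{\mathbf z\ne0}\mathbf z^{\mathbf n}|\mathbf z|^{q-n}d\nu_t .$$
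Apply $(-\partial_{\mathbf s})^{\mathbf n}$ to (7.5), set every $s_i$ equal to $s$, and integrate against $s^{n-q-1}ds/\Gamma(n-q)$. Each term has absolute integral at most $C|\mathbf z|^q$, so Fubini's theorem applies. Writing $(x)_k=x(x+1)\cdots(x+k-1)$, we obtain the integrated form of
$$F_{\mathbf n}'=a_\beta\sum_i\sum_{k=0}^{n_i}\binom{n_i}k(-\beta)_k\frac{\Gamma(n-k+\beta-q)}{\Gamma(n-q)}F_{\mathbf n-(k-1)\mathbf e_i}. \tag{7.6}$$
Since $\sum_iF_{\mathbf n+\mathbf e_i}=F_{\mathbf n}$, the terms with $k\le1$ add up to
$$a_\beta\,\frac{\Gamma(n+\beta-q)-n\beta\,\Gamma(n-1+\beta-q)}{\Gamma(n-q)}\,F_{\mathbf n}.$$

Taking $n=1$ and summing over the colours gives
$$\int|\mathbf z|^qd\nu_t=|\mathbf z_0|^q\exp\big(-ta_\beta q\Gamma(\beta-q)/\Gamma(1-q)\big).$$
Letting $q\downarrow0$ shows that $\nu_t(\{0\})=0$. The formula then identifies the law of $\log|\mathbf z|$ and proves the first assertion.

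Now let $q\downarrow0$ in (7.6). For $k\ge2$ we have $a_\beta(-\beta)_k\Gamma(n-k+\beta)/\Gamma(n)=\mathfrak r_{n,k}$. The diagonal coefficient depends only on $n$. The case of a single colour, where $F_{\mathbf n}\equiv1$, shows that it equals $-\sum_k\binom nk\mathfrak r_{n,k}$. Thus the limiting moments solve (7.4), which proves the second assertion. ∎

Propositions 6.1 and 7.2 hold along every admissible sequence, and their limits are continuous in $\mathbf z_0$. By a subsequence argument, they also hold conditionally, in probability, for random initial states for which $V$ and $\log Z$ are tight. By (5.2) and Propositions 5.3 and 7.2, the state at any time $tT_N$ is of this kind.

**Proof of Theorem 2.3.** Use a single colour. Proposition 7.2 and the Markov property give survival and the convergence of the finite-dimensional distributions. Proposition 6.1 gives the profile. ∎

### 7.3 From colours to ancestors

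**Proof of Theorem 2.4.** Fix $0=s_0<s_1<\dots<s_k<t$ and put $t_j=(t-s_j)T_N$. At each of the times $t_k<\dots<t_1$, give every living individual a new *mark*. The mark consists of an independent uniform label in $[0,1]$ and the position $x-\log Z$ of the individual relative to the front. Individuals keep all their marks and pass them to their offspring.

Partition $[0,1]\times\mathbb R$ into finitely many rectangles. Let the colour of an individual be the list of rectangles containing its marks. Write $\mathbf p_j^-$ and $\mathbf p_j^+$ for the vector $\mathbf Z/Z$ just before and just after the marking at $t_j$, and $\mathbf p_0^-$ for its value at $t_0$. The following statements hold up to errors that vanish in probability.

(i) Given the population at $t_0$, the colours of the sample are independent draws from $\mathbf p_0^-$. This follows from Proposition 6.1.

(ii) Given the history up to and including the marking at $t_{j+1}$, any fixed number of independent draws from $\mathbf p_j^-$ can be generated as follows. Run $\Pi$ for time $s_{j+1}-s_j$, and colour its blocks by independent draws from $\mathbf p_{j+1}^+$. This is Proposition 7.2.

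(iii) A draw from $\mathbf p_j^+$ is a draw from $\mathbf p_j^-$, together with the rectangle containing an independent point of law $\mathrm{Leb}\otimes\pi$. For the position, this follows from Proposition 6.1. For the label, it follows from Chebyshev's inequality, since the conditional variance of each new $Z^i$ is at most
$$\sum_l(e^{x_l}/N)^2\le(N^{1-p'}Y_{p'})^{2/p'}\to0 .$$

Apply (i), and then (ii) and (iii) alternately, using the Markov property of $\Pi$. Since the rectangles were arbitrary, the array of marks carried by the sample converges in law. The limit is obtained by giving each block of each $\Pi_{s_j}$ an independent mark of law $\mathrm{Leb}\otimes\pi$.

For each $N$, given the genealogy and the positions, the labels are independent uniform variables indexed by the blocks. This remains true of any joint subsequential limit of partitions and marks. In such a limit, the partitions are therefore recovered almost surely by grouping equal labels. This proves finite-dimensional convergence and part 2.

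Finally, suppose that $\beta=2$, and fix a compact subinterval of $[0,t)$. Take a fine grid of times. With probability close to one, consecutive values of $\Pi$ on the grid differ by at most one binary merger, and the same then holds for $\Pi^N$ when $N$ is large. Since partitions only become coarser, both paths make at most one jump in each cell of the grid. Convergence on the grid therefore implies Skorohod convergence of the right-continuous versions. ∎

## Appendix: Technical lemmas

**Proof of Lemma 5.2.** Put $t=n\sigma^2$. For $\theta\ge A$ we have $r^n\le e^{-100t}$. Moreover, $e^{-50t-z^2/(8t)}\le e^{-5|z|}$ and
$$|\mathfrak n_t'(z)|+|z|\,|\mathfrak n_t''(z)|\le C|z|(t+z^2)^{-3/2}e^{-z^2/(8t)} .$$
Since $1/\theta\le C\sigma^2$, we can compare the sums over $n$ with the integrals of the decreasing functions $t^{-1/2}e^{-50t}$ and $|z|(t+z^2)^{-3/2}$. This gives
$$G(z)+|G'(z)|+|z||G''(z)|\le Ce^{-5|z|}.$$
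The assertions about $b_p$ follow from the mean value theorem and $\theta\sigma^2\le2$. ∎

**Proof of Lemma 7.1.** By (7.1),
$$\Theta(y)=\frac{c_N\theta}{\kappa_N}\,\mathbb E\,\vartheta(yW/\theta),\qquad\vartheta(s)=1-(1+s)e^{-s}.$$
Since $0\le s\vartheta'\le2\vartheta$, we have $0\le y\Theta'\le2\Theta$. Likewise $0\le y\omega'\le\omega$, so $Q\omega=(1+o(1))\omega$. Here and up to (A.3), error terms are uniform in $y$.

Equation (7.1) also says that
$$(\omega/y)'=-(\kappa_N/c_N)\,\Theta/y^2. \tag{A.1}$$
Let $J$ be Gaussian with mean and variance $\sigma^2$. Completing the square gives
$$(L-1)\omega(y)=(\theta+1)\,\mathbb E\big[e^{-J}\omega(ye^J)-\omega(y)\big].$$
Regarding $\Theta$ as a function of $\xi=\log y$, we deduce that
$$\Theta(\xi)=\omega\,Q\omega+\frac{\kappa_N}{c_N}(\theta+1)\,\mathbb E\int_0^Je^{-s}\Theta(\xi+s)\,ds. \tag{A.2}$$
The integral equals $\Theta(\xi)(J+O(J^2e^{|J|}))$, so the last term is $O(\kappa_N)\Theta(\xi)$. If $\kappa=0$, it follows that $\Theta=(1+o(1))\omega^2$.

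If $\kappa>0$, write $\Theta=e^{\alpha_N\xi}\Upsilon$ and put
$$\widetilde\Upsilon(\xi)=(\theta+1)\,\mathbb E\int_0^Je^{(\alpha_N-1)s}\int_0^s\Upsilon(\xi+s')\,ds'\,ds .$$
This integrates $\Upsilon$ against a positive kernel that concentrates at zero and has mass tending to one. As $\log\Upsilon$ is uniformly Lipschitz, $\widetilde\Upsilon=(1+o(1))\Upsilon$.

The definition of $\alpha_N$ says precisely that
$$\frac{\kappa_N}{c_N}(\theta+1)\,\mathbb E\int_0^Je^{(\alpha_N-1)s}ds=1.$$
Hence (A.2) reads $-(\kappa_N/c_N)\widetilde\Upsilon'=e^{-\alpha_N\xi}\omega\,Q\omega$. Since $\Theta$ is bounded, $\widetilde\Upsilon$ vanishes at $+\infty$. Integrating, and returning to the variable $y$, we get
$$\Theta(y)=(1+o(1))(1+\alpha)\int_1^\infty\omega(ys)^2s^{-\alpha_N-1}ds. \tag{A.3}$$

For every $\kappa$ we have $\omega(y)^2\le Cy^{p'}$, and hence $\Theta(y)\le Cy^{p'}$. Integrating (A.1) proves the first assertion. In particular, $\omega(y)\sim y$ as $y\to0$, uniformly in $N$. If $\kappa>0$, then also $\omega(y)\asymp\min(y,1)$.

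We claim that, as $N\to\infty$ and $y\to0$,
$$\Theta(y)\sim\begin{cases}\dfrac{1+\kappa}{1-2\kappa}\,y^2,&\kappa<1/2,\\[2mm]3y^2\displaystyle\int_1^{1/y}s^{1-\alpha_N}ds,&\kappa=1/2,\\[2mm](1+\alpha)\,\Omega\,y^{\alpha_N},&\kappa>1/2.\end{cases} \tag{A.4}$$
The first case is immediate for $\kappa=0$, and follows from (A.3) by dominated convergence for $0<\kappa<1/2$.

In the second case, for fixed $\iota>0$ the range $s>\iota/y$ contributes $O(y^{\alpha_N})$ to (A.3). This is negligible, because $\int_y^1s^{1-\alpha_N}ds\to\infty$. For the same reason, multiplying the upper limit in (A.4) by a constant does not change the asymptotics.

In the third case, the functions $\omega$ are increasing, uniformly bounded and $1$-Lipschitz. By (7.1) and the first assertion, any limit point solves the problem defining $\omega_*$. So $\omega\to\omega_*$, and dominated convergence applies after substituting $ys$ for $s$.

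From (2.1),
$$I_\beta=\frac2\beta\,C_\kappa^\beta\,\mathrm B(2-\beta\kappa,\,1+2\beta+\beta\kappa).$$
Together with (A.4) and (2.3), this gives the stated limit of $R_N$.

It remains to bound $R_N$. For $y\ge1$ and $\beta=2$, we use that $\Theta(y)/y^2$ is nonincreasing, and take $p''=2$. If $\beta<2$, then (A.3) shows that $\Theta(y)/y^{\alpha_N}$ is nonincreasing up to a factor $1+o(1)$, and we take $p''\in(\alpha,p_*)$.

For $y\le1$, it suffices that $\Theta(y)/y$ be nondecreasing on $(0,1]$ up to a constant factor. This is clear if $\kappa=0$. If $\kappa>0$, then (A.3) shows that $\Theta(y)/y$ is comparable to the average of the decreasing function $s^{1-\alpha_N}$ over $[1,2/y]$, and this average increases with $y$. ∎
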